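\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsthm,amsmath,amssymb,mathrsfs,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*),font=\normalfont}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\urho}{\underline{\rho}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The critical Gibbs measure and the maximum of branching random walk in an arbitrary time-dependent environment}
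\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $W_n(\beta)$ and $M_n$ be the partition function and the maximum of a branching random walk whose reproduction law depends on the generation. We impose uniform bounds on these laws, but no condition on how they vary in time. We construct a positive random variable $Z_\infty$, which takes the place of the limit of the derivative martingale, and prove that, for an explicit critical inverse temperature $\theta$ and deterministic sequences $(c_n)$ and $(m_n)$,
\[
\frac{W_n(\theta)}{c_n}\xrightarrow[n\to\infty]{}Z_\infty\quad\text{in probability},
\qquad
\P(M_n-m_n\le y)\xrightarrow[n\to\infty]{}\E\bigl[\exp(-\e^{-\theta y}Z_\infty)\bigr].
\]
We also prove that the critical Gibbs measure converges, and that the Gibbs measures at lower temperatures have Poisson--Dirichlet limits. This carries the limit theorems of Lalley and Sellke, A\"id\'ekon, A\"id\'ekon and Shi, and Madaule over to arbitrary environments. In particular, the centered maximum in a stationary ergodic environment converges in quenched law, where previously tightness was known. The proof uses no ballot estimate.
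\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the front of a branching random walk whose reproduction law changes from one generation to the next. For a homogeneous walk, a single random variable, the limit of the derivative martingale, governs both the Gibbs measure at critical temperature and the extremal particles. For branching Brownian motion, Maillard and Pain \cite{MP1,MP2} went beyond this first-order picture and found its 1-stable fluctuations, motivated by the universality of these features. Here we address the universality of the picture itself, which was open even for an i.i.d.\ sequence of reproduction laws. We show that it holds for every sequence of laws obeying uniform bounds, however irregular.

\subsection{Definitions and results}

\paragraph{Definitions.}
For each $k\ge0$, we are given the law of a finite point process $(\xi_{k,1},\dots,\xi_{k,L_k})$ on $\R$. This deterministic sequence of laws is the \emph{environment}. Generation $0$ consists of one particle at the origin. Each particle of generation $k$ gives birth to children whose displacements from their parent form an independent copy of the $k$-th point process. The displacements of siblings may depend on one another and on their number in any way. We assume:
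\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $L_k\ge1$ a.s.\ for every $k$, and $\inf_k\P(L_k\ge2)>0$;
\item\label{H2} for every $b\in\R$, $\sup_k\E\bigl[(\sum_i\e^{b\xi_{k,i}})^2\bigr]<\infty$;
\item\label{H3} the intensity measure $\E[\sum_i\delta_{\xi_{k,i}}]$ has a density $\rho_k$, and $\sup_k\|\rho_k(\cdot+s)-\rho_k\|_{L^1}\to0$ as $s\to0$.
\end{enumerate}
If only finitely many different laws occur, \ref{H3} just asks for absolutely continuous intensities. The assumptions also hold for binary branching Brownian motion observed at integer times, when its branching rate and its variance are arbitrary measurable functions of time with values in a compact subset of $(0,\infty)$.

We write $\T$ for the genealogical tree, $\partial\T$ for the set of its infinite rays, $\cN(n)$ for generation $n$ and $X_v$ for the position of $v$. The $\sigma$-algebra generated by the process up to generation $n$ is $\sF_n$, and $u\le v$ means that $v$ is $u$ or one of its descendants. If $Z$ is a measure on $\partial\T$, then $Z(u)$ is the mass of the set of rays through $u$. With the sign convention opposite to that of \cite{MP2}, set
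\[
M_n=\max_{v\in\cN(n)}X_v,\qquad
W_n(\beta,u)=\sum_{v\in\cN(n),\,v\ge u}\e^{\beta X_v},\qquad
W_n(\beta)=\sum_{v\in\cN(n)}\e^{\beta X_v}.
\]
Finally, let $\kappa_k(b)=\log\E[\sum_i\e^{b\xi_{k,i}}]$, and define the \emph{critical inverse temperature} $\theta$ by
\begin{equation}\label{eq:theta}
I(b)=\limsup_{n\to\infty}\frac1n\sum_{k<n}\bigl(b\kappa_k'(b)-\kappa_k(b)\bigr),
\qquad \theta=\sup\{b>0:I(b)<0\}.
\end{equation}

\paragraph{Background.}
Suppose first that the environment is constant, so that $\theta\kappa'(\theta)=\kappa(\theta)$. The derivative martingale
\[
D_n=\sum_{v\in\cN(n)}(n\kappa'(\theta)-X_v)\,\e^{\theta X_v-n\kappa(\theta)}
\]
then has a positive limit $D_\infty$, which enters three theorems. At critical temperature, A\"id\'ekon and Shi \cite{AS} proved that $\sqrt n\,\e^{-n\kappa(\theta)}W_n(\theta)$ converges in probability to a multiple of $D_\infty$. Madaule \cite{Mad16} extended this to functionals of the critical Gibbs measure, and it is this convergence whose fluctuations are studied in \cite{MP2}. At zero temperature, A\"id\'ekon \cite{Aid} proved that $M_n-n\kappa'(\theta)+\frac3{2\theta}\log n$ converges in law to a Gumbel variable shifted by $\theta^{-1}\log D_\infty$, as Bramson \cite{Bra} and Lalley and Sellke \cite{LS87} had done for branching Brownian motion. In between, $W_n(\beta)$ has a stable limit and the Gibbs measure freezes \cite{Mad17,BRV}, as predicted by Derrida and Spohn \cite{DS}.

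Much less is known when the law depends on time. Fang \cite{Fang}, building on Bramson and Zeitouni \cite{BZ}, proved tightness of $M_n$ around its median under uniform assumptions. For an i.i.d.\ environment, Mallein and Mi\l o\'s \cite{MM} found the logarithmic correction to $M_n$, whose coefficient is in general larger than $3/(2\theta)$. For Gaussian displacements, Kriechbaum \cite{Kri} obtained tightness around an explicit function of the environment. Hong and Liang \cite{HL} studied the derivative martingale in the special case where all the reproduction laws have the same critical temperature. To our knowledge, none of the three theorems above was available for a general random environment, let alone for an arbitrary one.

\paragraph{Main result.}
For $n\ge1$ and $\beta>0$, choose real numbers $m_n$ and $c_n(\beta)>0$ such that
\[
\P(M_n\le m_n)=\tfrac12\qquad\text{and}\qquad\E\bigl[\exp(-W_n(\beta)/c_n(\beta))\bigr]=\tfrac12 .
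\]
This is possible because $M_n$ has no atom, by \ref{H3}.

\begin{thm}\label{thm:main}
Assume \ref{H1}--\ref{H3}. Then $\theta\in(0,\infty)$, and there is a random measure $Z$ on $\partial\T$ with the following properties. It is a measurable function of the branching random walk, and it is a.s.\ finite, atomless and of full support. With $Z_\infty=Z(\partial\T)$, we have, as $n\to\infty$:
\begin{enumerate}
\item For every $u\in\T$, $W_n(\theta,u)/c_n(\theta)\to Z(u)$ in probability. In particular, $W_n(\theta)/c_n(\theta)\to Z_\infty$ in probability.
\item For every $\beta>\theta$, $\lambda>0$ and $k\ge0$, almost surely,
\[
\E\bigl[\exp(-\lambda W_n(\beta)/c_n(\beta))\bigm|\sF_k\bigr]\longrightarrow\E\bigl[\exp(-\lambda^{\theta/\beta}Z_\infty)\bigm|\sF_k\bigr].
\]
\item For every $y\in\R$ and $k\ge0$, almost surely,
\[
\P(M_n-m_n\le y\mid\sF_k)\longrightarrow\E\bigl[\exp(-\e^{-\theta y}Z_\infty)\bigm|\sF_k\bigr].
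\]
\end{enumerate}
\end{thm}

With $k=0$, part (iii) says that $M_n-m_n$ converges in law to $(G+\log Z_\infty)/\theta$, where $G$ is an independent standard Gumbel variable. Letting $k\to\infty$ after $n\to\infty$ gives the conditional form of Lalley and Sellke. For $0<\beta<\theta$, the additive martingale $W_n(\beta)/\E[W_n(\beta)]$ has a limit of mean one, by a classical argument (Lemma~\ref{lem:additive}).

\begin{rem}
The proof gives deterministic functions $h_n$ such that $\sum_{v\in\cN(n)}h_n(X_v)\e^{\theta X_v}\to Z_\infty$ a.s. These sums replace the derivative martingale. In a constant environment, (i) and \cite{AS} show that $Z_\infty$ is a multiple of $D_\infty$.
\end{rem}

\begin{rem}
Some uniformity is needed: if the displacements in generation $k$ are bounded by $2^{-k}$, then $M_n$ has a bounded a.s.\ limit. No regularity in time is needed, however, and the averages in \eqref{eq:theta} do not have to converge.
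\end{rem}

\paragraph{The Gibbs measures and the extremal process.}
Let $\mu_{n,\beta}(u)=W_n(\beta,u)/W_n(\beta)$ be the Gibbs weight of the descendants of $u$, and let $\mu=Z/Z_\infty$.

\begin{cor}\label{cor:gibbs}
For every $u\in\T$, $\mu_{n,\theta}(u)\to\mu(u)$ in probability. For $\beta>\theta$ and $k\ge0$, conditionally on $\sF_k$, the vector $(\mu_{n,\beta}(u))_{u\in\cN(k)}$ converges in law to $(\nu(u))_{u\in\cN(k)}$, where $\nu=\sum_ip_i\delta_{\zeta_i}$. Here, given the branching random walk, $(p_i)$ has the Poisson--Dirichlet law with parameters $(\theta/\beta,0)$, and the $\zeta_i$ are i.i.d.\ with law $\mu$ and independent of $(p_i)$.
\end{cor}

The shape of the clusters of extremal particles depends on the most recent reproduction laws, so one cannot expect the whole extremal process to converge. The next theorem shows that this affects only a deterministic factor in its Laplace functional.

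\begin{thm}\label{thm:extremal}
Assume \ref{H1}--\ref{H3}. For every $y\in\R$, the sequence $(\#\{v\in\cN(n):X_v\ge m_n+y\})_{n\ge1}$ is tight. For every nondecreasing $f\colon\R\to[0,\infty]$ vanishing near $-\infty$, there is a bounded deterministic sequence $C_n(f)\ge0$ such that, for all $k\ge0$ and $s\in\R$, almost surely,
\[
\E\Bigl[\exp\Bigl(-\sum_{v\in\cN(n)}f(X_v-m_n+s)\Bigr)\Bigm|\sF_k\Bigr]
-\E\bigl[\exp(-C_n(f)\,\e^{\theta s}Z_\infty)\bigm|\sF_k\bigr]\xrightarrow[n\to\infty]{}0 .
\]
\end{thm}

This is the form taken by the Laplace functional of a randomly shifted decorated Poisson process, see \cite{SZ}.

\paragraph{Random environment.}
Suppose now that the environment is a stationary ergodic sequence, with values in a family of laws satisfying \ref{H1}--\ref{H3} uniformly. Write $\mathbf E$ for the expectation over the environment.

\begin{cor}\label{cor:random}
For almost every environment, Theorems~\ref{thm:main} and~\ref{thm:extremal} and Corollary~\ref{cor:gibbs} hold under the quenched law, and $\theta$ is the unique positive solution of $\mathbf E[\theta\kappa_0'(\theta)-\kappa_0(\theta)]=0$.
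\end{cor}

\subsection{Motivations and comments}

The proofs in \cite{Aid,AS,Mad16,MP2} rest on sharp estimates for a centered random walk staying above a barrier. In an i.i.d.\ environment the barrier is itself a random walk, and even the exponent of the survival probability is not explicit \cite{MM}. In an arbitrary environment there are no such asymptotics to look for. Theorem~\ref{thm:main} shows that barrier estimates are needed only to compute the normalizations $m_n$ and $c_n(\beta)$. The existence and the form of the limits have a softer cause.

The closest earlier method is the intersection argument of Kolmogorov, Petrovskii and Piskunov \cite{KPP}: a solution of the F-KPP equation started from a step is steeper than any other. It yields convergence of the centered profile for independent log-concave displacements \cite{Bac}, and for heterogeneous reaction--diffusion equations \cite{Nad}. Lalley and Sellke \cite{LS92} used a related crossing argument for time-homogeneous branching diffusions with space-dependent coefficients. For Brownian or independent log-concave displacements in a time-dependent environment, the mere existence of a limit law for $M_n-m_n$ can be obtained in this way too. But the argument requires exact preservation of the number of intersections, which fails for general displacements, and it does not by itself identify the limit. Models whose variance is a function of $k/n$ \cite{MZ} are a different problem, since their environment changes with the horizon $n$.

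We do not compute $m_n$ or $c_n(\beta)$, and in a constant environment our assumptions are stronger than those of \cite{Aid,AS}. We also leave open the counterpart of \cite{MP1,MP2}, namely the size and the law of the fluctuations of $W_n(\theta)/c_n(\theta)-Z_\infty$ in a random environment.

\paragraph{Proof ideas.}
The law of $M_n$ and the Laplace transform of $W_n(\beta)$ solve the same nonlinear recursion, run backwards from generation $n$. Their subsequential limits solve it at all times. Through its multiplicative martingale, each such solution defines a random measure on $\partial\T$; this device goes back to Neveu \cite{Nev} and is standard for the smoothing transform \cite{ABM}. We must show that all these limiting measures are proportional.

We first prove that steepness is preserved \emph{up to a constant factor}, uniformly in time. The reason is that two walks with light tails are unlikely to exchange their order without coming close. We then remove the constant by a zero--one argument. If two limiting measures were not proportional, we could split $\partial\T$ into two sets carrying different proportions of them. The solutions attached to these sets can be multiplied by arbitrarily large factors, and this violates approximate steepness whatever the constant is. Applied to a solution and its translates, proportionality produces the factor $\e^{\theta s}$, and with it the Gumbel and stable laws.

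\subsection{Organization of the paper and notation}

Section~\ref{sec:strategy} states five intermediate results. After some preliminaries in Section~\ref{sec:prelim}, they are proved in Sections~\ref{sec:harnack} to~\ref{sec:rigidity}, and they are combined in Section~\ref{sec:main}. Assumptions \ref{H1}--\ref{H3} are in force throughout. The letters $c$ and $C$ denote positive constants whose values may change from line to line. They may depend on the bounds in \ref{H1}--\ref{H3} and on fixed parameters such as $B$ or $\beta$, but never on a generation or a position. We write $x_+=\max(x,0)$. Under $\P_{k,x}$, the process starts from one particle of generation $k$ at position $x$, and generations keep their original numbers.

\section{Strategy of the proof}\label{sec:strategy}

\subsection{Solutions of the recursion and measures on the boundary}

For measurable $\phi\colon\R\to[0,1]$, set
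\[
T_k\phi(x)=1-\E\Bigl[\prod_{i}\bigl(1-\phi(x+\xi_{k,i})\bigr)\Bigr].
\]
A \emph{solution up to time $n$} is a sequence $(\phi_k)_{k\le n}$ with $\phi_k=T_k\phi_{k+1}$ for $k<n$. Equivalently,
\begin{equation}\label{eq:McKean}
\phi_k(x)=1-\E_{k,x}\Bigl[\prod_{v\in\cN(n)}(1-\phi_n(X_v))\Bigr].
\end{equation}
An \emph{entire solution} is a sequence $(\phi_k)_{k\ge0}$ satisfying the recursion for all $k$. A solution is \emph{nondecreasing} if every $\phi_k$ is. We use the terminal conditions $\1_{x>a}$ and $g_\beta(x-a)$, where $g_\beta(x)=1-\exp(-\e^{\beta x})$. They give respectively
\[
\phi_k(x)=\P_{k,x}(M_n>a)\qquad\text{and}\qquad\phi_k(x)=1-\E_{k,x}\bigl[\exp(-\e^{-\beta a}W_n(\beta))\bigr].
\]
By Helly's theorem and dominated convergence, any sequence of nondecreasing solutions up to times $n\to\infty$ has a subsequence converging, for every $(k,x)$, to a nondecreasing entire solution.

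If $\phi$ is entire, the product in \eqref{eq:McKean} is a bounded martingale in $n$. Hence
\[
Z^\phi(u)=\lim_{n\to\infty}\sum_{v\in\cN(n),\,v\ge u}-\log(1-\phi_n(X_v))\in[0,\infty]
\]
exists a.s.\ for all $u$, and it equals the sum of its values at the children of $u$. Writing $Z^\phi$ for its value at the initial particle, we have $\phi_k(x)=1-\E_{k,x}[\exp(-Z^\phi)]$. We call $\phi$ \emph{regular} if, $\P_{k,x}$-a.s.\ for every $(k,x)$,
\[
Z^\phi<\infty\qquad\text{and}\qquad\max_{v\in\cN(n)}\phi_n(X_v)\xrightarrow[n\to\infty]{}0.
\]
In that case,
\begin{equation}\label{eq:sum}
Z^\phi(u)=\lim_{n\to\infty}\sum_{v\in\cN(n),\,v\ge u}\phi_n(X_v).
\end{equation}

Conversely, let $Y$ be a measurable function, with values in $[0,\infty)$, of a family tree marked by generations and positions. Write $Y(u)$ for its value on the subtree rooted at $u$. We call $Y$ a \emph{mass functional} if, $\P_{k,x}$-a.s.\ for every $(k,x)$, its value at the root is the sum of its values at the children of the root. It then defines a finite measure on $\partial\T$, also denoted by $Y$. Equalities and inequalities between mass functionals are meant $\P_{k,x}$-a.s.\ for every $(k,x)$; by the branching property, they then hold between the measures. Set
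\[
\psi^Y_k(x)=1-\E_{k,x}[\e^{-Y}].
\]
Since $\E_{k,x}[\e^{-Y}\mid\sF_n]=\prod_{v\in\cN(n)}(1-\psi_n^Y(X_v))$, the sequence $\psi^Y$ is an entire solution and $Z^{\psi^Y}=Y$. By concavity, $Y\le\lambda Y'$ with $\lambda\ge1$ implies $\psi^Y\le\lambda\psi^{Y'}$.

Let $Y^{(s)}$ be the value of $Y$ on the tree with all positions translated by $s$, so that $\psi^{Y^{(s)}}=\psi^Y(\cdot+s)$. We call $Y$ \emph{monotone} if $Y^{(s)}\ge Y$ for all $s\ge0$. Then $\psi^{\lambda Y}$ is nondecreasing for every $\lambda>0$. If $\phi$ is regular and nondecreasing, then $Z^\phi$ is a monotone mass functional.

\subsection{Main steps of the proof}

\paragraph{First step.}
We bound the slope of nondecreasing solutions. For $B\ge1$, let $\cH_B$ be the class of nondecreasing functions $\phi\colon\R\to[0,\infty)$ such that $\phi(x+s)\le B\e^{Bs}\phi(x)$ for all $x\in\R$ and $s\ge0$.

\begin{prop}\label{prop:harnack}
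There is $A\ge1$ such that every nondecreasing solution up to time $n$ satisfies
\[
\phi_k(x+s)\le A\e^{As}\max\bigl(\phi_k(x),\e^{k-n}\bigr),\qquad k\le n,\ x\in\R,\ s\ge0 .
\]
In particular, if $\phi$ is a nondecreasing entire solution, then $\phi_k\in\cH_A$ for all $k$.
\end{prop}

The constant $A$ is fixed from now on. The next result says that at very low temperature the partition function is carried by the extremal particles. It will let us replace the terminal condition $\1_{x>a}$, whose slope is infinite, by $g_B(x-a)$.

\begin{prop}\label{prop:local}
Let $B=2A+1$. There is $C$ such that, for all $n\ge1$ and $a\in\R$,
\[
1-\E\bigl[\exp(-\e^{-Ba}W_n(B))\bigr]\le C\max\bigl(\P(M_n>a),\e^{-n}\bigr).
\]
\end{prop}

\paragraph{Second step.}
For $\Gamma\ge1$, we say that a function $\phi$ is \emph{$\Gamma$-steeper} than a function $\psi$ if there is no pair $x<y$ such that
\[
\phi(x)>\Gamma\psi(x)\qquad\text{and}\qquad\psi(y)>\Gamma\phi(y).
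\]
For solutions, we require this at every time $k$. The property passes to pointwise limits. It is important that the constant $\Gamma$ below does not depend on $n$.

\begin{prop}\label{prop:steep}
For all $B,\Gamma_0\ge1$, there is $\Gamma$ with the following property. Let $\phi,\psi$ be solutions up to time $n$, with $\phi_n,\psi_n\in\cH_B$. If $\phi_n$ is $\Gamma_0$-steeper than $\psi_n$, then $\phi_k$ is $\Gamma$-steeper than $\psi_k$ for all $k\le n$.
\end{prop}

\paragraph{Third step.}
We show that the limiting solutions are regular and that their measures are proportional.

\begin{prop}\label{prop:regular}
Every nondecreasing entire solution $\phi$ with $\phi_0(-\infty)=0$ is regular, and the measure $Z^\phi$ is a.s.\ atomless.
\end{prop}

\begin{prop}\label{prop:rigid}
Let $\phi,\phi'$ be regular nondecreasing entire solutions, with $\phi\not\equiv0$, and put $Z=Z^\phi$, $Z'=Z^{\phi'}$. Assume that, for some $\Gamma$, $\phi$ is $\Gamma$-steeper than every nondecreasing entire solution. Assume also one of the following:
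\begin{enumerate}
\item $Z'\le CZ$ for some constant $C$;
\item for some $\Gamma'$, $\phi'$ is $\Gamma'$-steeper than $\psi^{\lambda Z}$ for every $\lambda>0$.
\end{enumerate}
Then $Z'=cZ$ for a deterministic constant $c\ge0$.
\end{prop}

\section{Preliminary results}\label{sec:prelim}

\subsection{Some consequences of the assumptions}

Let $\urho_k\le\rho_k$ be the probability density of the displacement of a uniformly chosen child. The integral of $\rho_k$ over an interval of length $s$ is at most $\|\rho_k(\cdot+s)-\rho_k\|_{L^1}$, so it is uniformly small for small $s$. Together with \ref{H1} and \ref{H2}, this gives $R,c>0$ such that, for every $k$,
\begin{align}
&\P(\text{at least two of the $\xi_{k,i}$ lie in }[-R,R])\ge c,\label{eq:two}\\
&\P(|z|\le R,\ |z'|\le R,\ z-z'\ge c)\ge c\quad\text{for independent $z,z'$ with density }\urho_k.\label{eq:spread}
\end{align}
For the same reasons, $\kappa_k,\kappa_k',\kappa_k''$ are bounded and $\kappa''_k$ is bounded away from $0$, uniformly in $k$ and on compact sets. Thus $I$ is continuous and strictly increasing on $[0,\infty)$. Since $I(0)<0$ by \ref{H1}, we have $\theta>0$.

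\begin{lem}\label{lem:shift}
For all $b\ge0$ and $\delta>0$, there are $h,C>0$ such that, for all $k$ and $|s|\le h$,
\[
\int_\R\bigl(\rho_k(z+s)-C\urho_k(z)\bigr)_+\,\e^{b|z|}\diff z\le\delta .
\]
\end{lem}

\begin{proof}
For $b=0$, the integral is at most $\|\rho_k(\cdot+s)-\rho_k\|_{L^1}+\E[(L_k-C)_+]$, which is uniformly small by \ref{H3} and \ref{H2}. The general case follows from the Cauchy--Schwarz inequality, since $\int\rho_k(z+s)\e^{2b|z|}\diff z$ is bounded for $|s|\le1$.
\end{proof}

\subsection{Linearization of the recursion}

For $\phi,\psi\colon\R\to[0,1]$, define
\[
K_k^{\phi,\psi}(x,\diff z)=\int_0^1\E\Bigl[\sum_i\delta_{\xi_{k,i}}(\diff z)\prod_{j\ne i}\bigl(1-(r\phi+(1-r)\psi)(x+\xi_{k,j})\bigr)\Bigr]\diff r,
\qquad K_k^\phi=K_k^{\phi,0}.
\]
Differentiating $T_k(r\phi+(1-r)\psi)$ in $r$ gives
\begin{equation}\label{eq:linear}
T_k\phi(x)-T_k\psi(x)=\int K_k^{\phi,\psi}(x,\diff z)\,(\phi-\psi)(x+z).
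\end{equation}
The kernel is symmetric in $(\phi,\psi)$ and nonincreasing in each of these functions. As $\int_0^1(1-r)^{L-1}\diff r=1/L$, we have
\begin{equation}\label{eq:K}
K_k^{\phi,\psi}\le K_k^\phi,\qquad\urho_k(z)\diff z\le K_k^\phi(x,\diff z)\le\rho_k(z)\diff z .
\end{equation}
The operator $T_k$ preserves order and commutes with translations. If $\psi\le\lambda\phi$ with $\lambda\ge1$, then $T_k\psi\le\lambda T_k(\psi/\lambda)\le\lambda T_k\phi$, by \eqref{eq:linear} and $K_k^{\psi}\le K_k^{\psi/\lambda}$. Hence $T_k$ preserves $\cH_B$. Moreover, \eqref{eq:K} and \ref{H2} give $C=C(B)$ such that
\begin{equation}\label{eq:onestep}
C^{-1}\phi\le T_k\phi\le C\phi\qquad\text{for every $[0,1]$-valued }\phi\in\cH_B.
\end{equation}

Let $Q_k\phi(x)=\int\rho_k(z)\phi(x+z)\diff z$ and $\Delta_k\phi=Q_k\phi-T_k\phi$. Select each child independently with probability $\phi(x+\xi_{k,i})$, and let $S$ be the number selected. Then $\Delta_k\phi(x)=\E[(S-1)_+]$, and $\1_{S\ge2}\le(S-1)_+\le\binom S2$. For nondecreasing $\phi$, this and \eqref{eq:two} yield
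\begin{equation}\label{eq:quad}
c\,\phi(x-R)^2\le\Delta_k\phi(x)\le\E\Bigl[L_k\sum_i\phi(x+\xi_{k,i})^2\Bigr].
\end{equation}

Finally, if $\phi$ is a solution and $\phi_k(x)>0$, then by \eqref{eq:linear},
\[
\Pi_k^\phi(x,\diff z)=K_k^{\phi_{k+1}}(x,\diff z)\,\frac{\phi_{k+1}(x+z)}{\phi_k(x)}
\]
is a probability measure. The Markov chain whose increments have these laws is the \emph{tagged walk} of $\phi$.

\subsection{Additive martingales and limits at infinity}

\begin{lem}\label{lem:additive}
If $0<b<\theta$, then $W_n(b)/\E[W_n(b)]$ converges a.s.\ to a limit of mean one. Moreover, there is a nondecreasing entire solution $\psi$ with $\psi_k(-\infty)=0$ and $\psi_k(+\infty)=1$ for every $k$.
\end{lem}

\begin{proof}
Let $\overline W_n=W_n(b)\exp(-\sum_{j<n}\kappa_j(b))$. For $p\in(1,2]$, the von Bahr--Esseen inequality \cite{vBE} bounds the $p$-th absolute moment of a sum of independent centered variables by twice the sum of their $p$-th absolute moments. Applied given $\sF_n$, it shows that
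\[
\E\bigl[|\overline W_{n+1}-\overline W_n|^p\bigr]\le C\exp\Bigl(\sum_{j<n}\bigl(\kappa_j(pb)-p\kappa_j(b)\bigr)\Bigr).
\]
We have $\kappa_j(pb)-p\kappa_j(b)\le(p-1)(b\kappa_j'(b)-\kappa_j(b))+C(p-1)^2$. As $I(b)<0$, the bound decays exponentially for $p$ close to $1$, so $\overline W_n$ converges a.s.\ and in $L^p$.

Now take $b>0$ so small that $\sup_j(\kappa_j(2b)-2\kappa_j(b))<0$. The limit $Y$ of $\overline W_n$ is a mass functional with $Y^{(s)}=\e^{bs}Y$. The same estimate with $p=2$ gives $\E_{k,x}[Y^2]\le C\,\E_{k,x}[Y]^2$, so $\P_{k,x}(Y>0)\ge c$ for all $(k,x)$. Therefore $\P_{k,x}(Y=0)\le\E_{k,x}[(1-c)^{\#\cN(n)}]$, which tends to $0$ because $\#\cN(n)\to\infty$ a.s.\ by \ref{H1}. Thus $\psi=\psi^Y$ has the required limits.
\end{proof}

For a nondecreasing entire solution $\phi$, letting $x\to\pm\infty$ in \eqref{eq:McKean} gives
\begin{equation}\label{eq:infinity}
1-\phi_0(\pm\infty)=\E\bigl[(1-\phi_k(\pm\infty))^{\#\cN(k)}\bigr].
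\end{equation}

\begin{lem}\label{lem:tight}
Let $\phi,\psi$ be nondecreasing entire solutions, with $0<\phi_0(0)<1$, and with $\psi_k(-\infty)=0$ and $\psi_k(+\infty)=1$ for all $k$. Assume that, for some $\Gamma$, $\phi$ is $\Gamma$-steeper than every translate of $\psi$. Then $\phi_k(-\infty)=0$ and $\phi_k(+\infty)=1$ for all $k$.
\end{lem}

\begin{proof}
Fix a sign and let $\alpha_k=\phi_k(\pm\infty)$. By \eqref{eq:infinity}, it suffices to rule out $0<\alpha_0<1$. In that case \eqref{eq:infinity} shows that $\alpha_k>0$ and $\alpha_k\to0$. Choose $k$ with $\alpha_k<1/(4\Gamma)$. On some half-line, we have $\alpha_k/2\le\phi_k\le1/(2\Gamma)$. There are $x<y$ in this half-line and $s\in\R$ such that $\psi_k(x+s)<\alpha_k/(2\Gamma)$ and $\psi_k(y+s)>1/2$. This contradicts the assumption.
\end{proof}

\section{Bounds on the slope: proofs of Propositions~\ref{prop:harnack} and~\ref{prop:local}}\label{sec:harnack}

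\subsection{A Harnack inequality}

The idea is to shift the tagged walk to the left, which can only increase the kernels, and to undo the shift at a step where this has bounded cost.

\begin{proof}[Proof of Proposition~\ref{prop:harnack}]
Let $\bar m=\sup_j\E[L_j]$, and choose $\delta>0$ with $2\e\bar m\sqrt\delta\le1/2$. By Lemma~\ref{lem:shift}, there are $h>0$ and $C_0\ge1$ such that the sets
\[
D_j=\{z\in\R:\rho_j(z)>C_0\urho_j(z+h)\}
\]
satisfy $\int_{D_j}\rho_j\le\delta$ for all $j$. Let $\ell=n-k\ge1$, and assume that $\phi_k(x)\ge\e^{-\ell}$. We claim that
\begin{equation}\label{eq:claimH}
\phi_k(x-h)\ge\phi_k(x)/(4C_0).
\end{equation}

Let $\widetilde\P$ be the law of the tagged walk started from $x_k=x$, with increments $z_j=x_{j+1}-x_j$. Write $K_j=K_j^{\phi_{j+1}}$. The law of $(z_k,\dots,z_{n-1})$ is
\[
\frac{\phi_n(x_n)}{\phi_k(x)}\prod_{j=k}^{n-1}K_j(x_j,\diff z_j)\le\e^\ell\prod_{j=k}^{n-1}\rho_j(z_j)\diff z_j .
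\]
The probability that $z_j\in D_j$ for at least $\ell/2$ indices is therefore at most $\e^\ell2^\ell\bar m^\ell\delta^{\ell/2}\le1/2$. So the expected number of indices with $z_j\notin D_j$ is at least $\ell/4$, and there is a deterministic $j\in[k,n)$ with $\widetilde\P(z_j\notin D_j)\ge1/4$.

Since $\phi_{i+1}$ is nondecreasing, $K_i(y-h,\cdot)\ge K_i(y,\cdot)$ for all $i$ and $y$. Iterating \eqref{eq:linear}, we get
\[
\phi_k(x-h)\ge\int\prod_{i=k}^{j-1}K_i(x_i,\diff z_i)\;\phi_j(x_j-h).
\]
By \eqref{eq:K} and the definition of $D_j$,
\[
\phi_j(x_j-h)\ge\int\urho_j(z+h)\phi_{j+1}(x_j+z)\diff z\ge\frac1{C_0}\int_{\R\setminus D_j}K_j(x_j,\diff z)\,\phi_{j+1}(x_j+z).
\]
Thus $\phi_k(x-h)\ge C_0^{-1}\phi_k(x)\,\widetilde\P(z_j\notin D_j)$, which proves \eqref{eq:claimH}.

It follows that the nondecreasing function $F=\max(\phi_k,\e^{k-n})$ satisfies $F(x+h)\le4C_0F(x)$ for all $x$. This also holds for $k=n$, since then $F=1$. Iteration gives the first assertion, and the second follows by letting $n\to\infty$.
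\end{proof}

\subsection{Localization at very low temperature}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\eta_k(x)=\P_{k,x}(M_n>a)$ for $k\le n$. We build a supersolution from
\[
\bar\eta_k(x)=\sum_{r=0}^\infty\e^{-Br}\eta_k(x+r).
\]
This function is nondecreasing and satisfies $\bar\eta_k(x+1)\le\e^B\bar\eta_k(x)$. Summing the inequalities $\int\urho_k(z)\eta_{k+1}(\cdot+z)\diff z\le\eta_k\le Q_k\eta_{k+1}$ over the translates, we find that
\begin{equation}\label{eq:bareta}
C^{-1}\bar\eta_{k+1}\le\bar\eta_k\le C\bar\eta_{k+1}.
\end{equation}

We first show that, with $\ep_k=\e^{k-n}$,
\begin{equation}\label{eq:squares}
\sum_{r=0}^\infty\e^{-Br}\eta_k(x+r)^2\le C\bigl(\bar\eta_k(x)+\ep_k\bigr)\bar\eta_k(x).
\end{equation}
Let $r_0\ge0$ be the first integer with $\eta_k(x+r_0)\ge\ep_k$. The terms with $r<r_0$ contribute at most $\ep_k\bar\eta_k(x)$. For $r\ge r_0$, Proposition~\ref{prop:harnack} gives $\eta_k(x+r)\le A\e^{A(r-r_0)}\eta_k(x+r_0)$. As $B>2A$, these terms contribute at most
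\[
C\e^{-Br_0}\eta_k(x+r_0)^2\le C\eta_k(x+r_0)\,\bar\eta_k(x).
\]
If $r_0=0$, then $\eta_k(x+r_0)\le\bar\eta_k(x)$. Otherwise, $\eta_k(x+r_0)\le A\e^A\ep_k$, by Proposition~\ref{prop:harnack} at the point $x+r_0-1$. This proves \eqref{eq:squares}.

Next, $Q_k\bar\eta_{k+1}=\bar\eta_k+\sum_r\e^{-Br}\Delta_k\eta_{k+1}(\cdot+r)$. Apply the upper bound in \eqref{eq:quad}, and then \eqref{eq:squares} at time $k+1$ and at the points $x+\xi_{k,i}$. Using $\bar\eta_{k+1}(x+z)\le C\e^{B|z|}\bar\eta_{k+1}(x)$, \ref{H2} and \eqref{eq:bareta}, we obtain a constant $C_1$ such that
\[
Q_k\bar\eta_{k+1}\le(1+C_1\ep_k)\bar\eta_k+C_1\bar\eta_k^2 .
\]
Let $\Lambda\ge1$ and $w=\min(1,\Lambda\bar\eta_{k+1})$. At a point $x$ where $\Lambda\bar\eta_k(x)\le1$, we have $w(x-R)\ge c\Lambda\bar\eta_k(x)$. The lower bound in \eqref{eq:quad} then gives, for some $c_1>0$ independent of $\Lambda$,
\[
T_kw(x)\le\Lambda(1+C_1\ep_k)\bar\eta_k(x)+(C_1\Lambda-c_1\Lambda^2)\bar\eta_k(x)^2 .
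\]
At the other points we use $T_kw\le1$. Hence, for every $\Lambda\ge\max(1,C_1/c_1)$,
\[
T_k\min(1,\Lambda\bar\eta_{k+1})\le\min\bigl(1,\Lambda(1+C_1\ep_k)\bar\eta_k\bigr).
\]
Finally, $g_B(\cdot-a)\le\min(1,\e^B\bar\eta_n)$, and $\prod_{k<n}(1+C_1\ep_k)$ is bounded in $n$. By backward induction, the solution $\phi$ with terminal condition $g_B(\cdot-a)$ satisfies $\phi_0(0)\le C\bar\eta_0(0)$. By Proposition~\ref{prop:harnack}, this is at most $C\max(\eta_0(0),\e^{-n})$.
\end{proof}

\section{Propagation of steepness: proof of Proposition~\ref{prop:steep}}\label{sec:steep}

\begin{proof}
All the functions $\phi_k,\psi_k$ belong to $\cH_B$. If $\phi_n$ or $\psi_n$ vanishes identically there is nothing to prove, so we may assume that all of them are positive. Set
\[
p_k=(1-\psi_k/\phi_k)_+,\qquad q_k=(1-\phi_k/\psi_k)_+ .
\]
By \eqref{eq:linear} and \eqref{eq:K}, $\phi_k(x)-\psi_k(x)\le\int K_k^{\phi_{k+1}}(x,\diff z)(\phi_{k+1}-\psi_{k+1})_+(x+z)$. The same holds with $\phi$ and $\psi$ exchanged. Hence, if $z$ and $z'$ are independent with laws $\Pi_k^\phi(x,\cdot)$ and $\Pi_k^\psi(y,\cdot)$,
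\begin{equation}\label{eq:submart}
p_k(x)q_k(y)\le\E\bigl[p_{k+1}(x+z)\,q_{k+1}(y+z')\bigr].
\end{equation}

By \eqref{eq:K} and \eqref{eq:onestep}, the densities of $z$ and $z'$ lie between $c\,\e^{-B|\cdot|}\urho_k$ and $C\e^{B|\cdot|}\rho_k$. Put $D=z-z'$. By \eqref{eq:spread}, $\P(D\ge c)\ge c$, so there is $\tau>0$ with $\E[\e^{\tau D}]\ge2$. By \ref{H2}, $\E[\e^{2\tau D}]\le C$. These constants do not depend on $k$, $x$, $y$ or the solutions. Consider the function
\[
V(d)=(1+\e^{-\tau d})\1_{d>0}.
\]
There is $d_0>0$ such that, for all $d>d_0$,
\begin{equation}\label{eq:V}
\begin{split}
\E[V(d-D)]&=1+\e^{-\tau d}\,\E[\e^{\tau D}]-\E\bigl[(1+\e^{\tau(D-d)})\1_{D\ge d}\bigr]\\
&\ge1+2\e^{-\tau d}-2C\e^{-2\tau d}\ge V(d).
\end{split}
\end{equation}

If $0<y-x\le d_0$, then
\[
\frac{\psi_k(x)}{\phi_k(x)}\cdot\frac{\phi_k(y)}{\psi_k(y)}\ge\frac1{B\e^{Bd_0}}.
\]
One of the two factors is thus at least $(B\e^{Bd_0})^{-1/2}$, and so is $1-p_k(x)q_k(y)$. At time $n$, the assumption gives $1-p_n(x)q_n(y)\ge1/\Gamma_0$ for all $x<y$. Let $\gamma=\frac12\min(1/\Gamma_0,(B\e^{Bd_0})^{-1/2})$. We claim that
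\[
1-p_k(x)q_k(y)\ge\gamma V(y-x)\qquad\text{for all }k\le n\text{ and }x,y\in\R .
\]
This is trivial for $y\le x$. Since $V\le2$, we have just checked it for $k=n$ and for $0<y-x\le d_0$. For $y-x>d_0$, it follows from the claim at time $k+1$, by \eqref{eq:submart} and \eqref{eq:V}.

Thus $p_k(x)q_k(y)\le1-\gamma$ whenever $x<y$. If we had $\phi_k(x)>\Gamma\psi_k(x)$ and $\psi_k(y)>\Gamma\phi_k(y)$, this product would exceed $1-2/\Gamma$. So $\Gamma=2/\gamma$ works.
\end{proof}

\section{Uniqueness of the limiting measure: proofs of Propositions~\ref{prop:regular} and~\ref{prop:rigid}}\label{sec:rigidity}

\subsection{Regularity}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
We work under $\P_{k,x}$. By \eqref{eq:infinity}, $\phi_k(-\infty)=0$. For $s\le0$, let $Z^s$ be the limit $Z^{\phi(\cdot+s)}$ attached to the translated solution. Then
\begin{equation}\label{eq:finite}
\P_{k,x}(Z^s=\infty)\le\phi_k(x+s)\xrightarrow[s\to-\infty]{}0 .
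\end{equation}
Fix $\ep>0$ and $s\le0$, and let $E$ be the event that $\max_{v\in\cN(n)}\phi_n(X_v)>\ep$ for infinitely many $n$. We show that $Z^s=\infty$ a.s.\ on $E$.

By Proposition~\ref{prop:harnack} and \eqref{eq:onestep}, there is $\delta=\delta(\ep,s)>0$ such that $\phi_n(y)>\ep$ implies $\phi_{n+1}(y-R+s)\ge2\delta$. Call a particle $u$ \emph{heavy} if $Z^s(u)>\delta$. A particle of generation $n+1$ at a position at least $y-R$ then satisfies $\E[1-\e^{-Z^s(u)}\mid\sF_{n+1}]\ge2\delta$, so it is heavy with conditional probability at least $\delta$. Let $H_n$ be the event that some particle of generation $n$ has two heavy children. By \eqref{eq:two}, on $E$ we have $\P_{k,x}(H_n\mid\sF_n)\ge c\delta^2$ for infinitely many $n$. L\'evy's zero--one law, applied to $\bigcup_{n\ge N}H_n$ for each $N$, shows that infinitely many $H_n$ occur a.s.\ on $E$.

The ancestors of a heavy particle are heavy. So on $E$ the heavy particles form a tree with infinitely many branch points. This tree contains arbitrarily large sets of vertices none of which is an ancestor of another. By additivity, $Z^s=\infty$. Letting $s\to-\infty$ in \eqref{eq:finite}, we get $\P_{k,x}(E)=0$.

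We have proved that $\max_v\phi_n(X_v)\to0$ a.s. Hence $Z^s=\lim_n\sum_v\phi_n(X_v+s)$ for all $s\le0$, and Proposition~\ref{prop:harnack} gives $Z^0\le A\e^{A|s|}Z^s$. By \eqref{eq:finite} again, $Z^0<\infty$ a.s. So $\phi$ is regular.

Put $Z=Z^\phi$. Since $(1-\e^{-z})^2=2(1-\e^{-z})-(1-\e^{-2z})$, we have
\[
\P_{k,x}\Bigl(\max_{v\in\cN(n)}Z(v)>\ep\Bigm|\sF_n\Bigr)\le(1-\e^{-\ep})^{-2}\sum_{v\in\cN(n)}\bigl(2\psi_n^Z-\psi_n^{2Z}\bigr)(X_v).
\]
Both $\psi^Z$ and $\psi^{2Z}\le2\psi^Z$ are regular, so the sum tends a.s.\ to $2Z-2Z=0$ by \eqref{eq:sum}. The nonincreasing sequence $\max_{v\in\cN(n)}Z(v)$ therefore tends to $0$, which means that $Z$ has no atom.
\end{proof}

\subsection{Splitting the boundary}

Let $\phi,\phi'$ be regular nondecreasing entire solutions. Put $Z=Z^\phi$, $Z'=Z^{\phi'}$ and $\Sigma=Z+Z'$. The mass functional $\Sigma$ is monotone, and $\psi^\Sigma\le\phi+\phi'$ is regular. For a ray $\zeta$, let $\zeta_n$ be its vertex in generation $n$, and set
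\[
\mathcal D(\zeta)=\liminf_{n\to\infty}Z(\zeta_n)/\Sigma(\zeta_n),
\]
with $0/0=0$. By the Lebesgue differentiation theorem on $\partial\T$, $\mathcal D$ is the density of $Z$ with respect to $\Sigma$. Fix $t\in(0,1)$, and define
\begin{equation}\label{eq:split}
E=\{\zeta:\mathcal D(\zeta)>t\},\qquad Y=\1_E\,\Sigma,\qquad Y'=\1_{E^c}\,\Sigma .
\end{equation}
Whether a ray belongs to $E$ can be read in the subtree of any of its vertices. Hence $Y$ and $Y'$ are mass functionals, and
\begin{equation}\label{eq:dominated}
Y\le Z/t,\qquad Y'\le Z'/(1-t).
\end{equation}
In particular, $\psi^{\lambda Y}$ and $\psi^{\lambda Y'}$ are regular for all $\lambda>0$. To compare them with $\phi$, we need them to be nondecreasing.

\begin{lem}\label{lem:monotone}
The mass functionals $Y$ and $Y'$ are monotone.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:harnack} and \eqref{eq:onestep}, we have $\psi^Y_{n+1}(x+z)\le\psi^\Sigma_{n+1}(x+z)\le C\e^{A|z|}\psi_n^\Sigma(x)$. By \eqref{eq:K} and Lemma~\ref{lem:shift}, there are then $h,C_0>0$ such that, for $0\le s\le h$ and all $n,x$,
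\begin{align*}
\psi_n^Y(x+s)&\le\int\rho_n(z-s)\,\psi_{n+1}^Y(x+z)\diff z\\
&\le C_0\int\urho_n(z)\psi^Y_{n+1}(x+z)\diff z+\int\bigl(\rho_n(z-s)-C_0\urho_n(z)\bigr)_+\psi^\Sigma_{n+1}(x+z)\diff z\\
&\le C_0\,\psi_n^Y(x)+\tfrac12\psi_n^\Sigma(x).
\end{align*}
Sum this over the descendants of a particle in generation $n$, and let $n\to\infty$. By \eqref{eq:sum}, $Y^{(s)}\le C_0Y+\frac12\Sigma$ as measures. Let $E^{(s)}$ be the set $E$ defined from the translated tree, so that $Y^{(s)}=\1_{E^{(s)}}\Sigma^{(s)}\ge\1_{E^{(s)}}\Sigma$. Since $Y$ vanishes outside $E$, we get
\[
\Sigma(E^{(s)}\setminus E)\le Y^{(s)}(E^{(s)}\setminus E)\le\tfrac12\Sigma(E^{(s)}\setminus E).
\]
Thus $\Sigma(E^{(s)}\setminus E)=0$. The same argument with $Y'$ gives $\Sigma(E\setminus E^{(s)})=0$. Hence $Y^{(s)}\ge Y$ and $Y'^{(s)}\ge Y'$ for $s\in[0,h]$. As this holds from every starting point, it extends to all $s\ge0$.
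\end{proof}

\subsection{Proportionality}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
We treat case (i) first, and use it in case (ii). In case (i), we may assume that $Z'\le Z$, by replacing $\phi'$ with $\psi^{Z'/C}$. In case (ii), we may assume that $\Gamma'=\Gamma$, by increasing one of the two constants.

Fix $t\in(0,1)$ and define $Y,Y'$ by \eqref{eq:split}. We show that one of them vanishes, a.s.\ from every starting point. Suppose not, and set
\[
\lambda=2\Gamma,\qquad\ep=\frac{t(1-t)}{\lambda\Gamma}.
\]
There is $(k,x)$ with $\P_{k,x}(Y>0)>0$. For $Y$-almost every ray $\zeta$, we have $Y(\zeta_j)/\Sigma(\zeta_j)\to1$ and $Y'(\zeta_j)/\Sigma(\zeta_j)\to0$. So, with positive probability, there is a particle $u$ such that
\[
Y(u)>\tfrac12\Sigma(u)+\ep^{-1}Y'(u).
\]
Multiply by $\lambda$ and apply \eqref{eq:sum} to $\psi^{\lambda Y}$, $\psi^\Sigma$ and $\psi^{\lambda Y'}$. For all large $n$, some descendant of $u$ in generation $n$ is then at a position where
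\[
\psi_n^{\lambda Y}>\Gamma\psi_n^\Sigma+\ep^{-1}\psi_n^{\lambda Y'} .
\]
This is a statement about deterministic functions, so for all large $n$ it holds at some deterministic point $x_n$. We have $\psi^\Sigma\ge\max(\phi,\phi')$, and $\psi^{\lambda Y}\le(\lambda/t)\phi$ by \eqref{eq:dominated}. By the choice of $\ep$, it follows that
\begin{equation}\label{eq:type1}
\psi_n^{\lambda Y}>\Gamma\max(\phi_n,\phi_n')\quad\text{and}\quad\phi_n>\Gamma\psi_n^{\lambda Y'}\qquad\text{at }x_n .
\end{equation}
In the same way, since $Y'$ does not vanish, for all large $n$ there is a point $x_n'$ such that
\begin{equation}\label{eq:type2}
\psi_n^{\lambda Y'}>\Gamma\max(\phi_n,\phi_n')\quad\text{and}\quad\phi_n'>\Gamma\psi_n^{\lambda Y}\qquad\text{at }x_n' .
\end{equation}
Fix such an $n$. The two conditions are incompatible at a single point, so $x_n\ne x_n'$. By Lemma~\ref{lem:monotone}, $\psi^{\lambda Y}$ and $\psi^{\lambda Y'}$ are nondecreasing entire solutions.

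If $x_n<x_n'$, then \eqref{eq:type1} and \eqref{eq:type2} contradict the fact that $\phi$ is $\Gamma$-steeper than $\psi^{\lambda Y'}$. If $x_n'<x_n$, they show that $\phi'$ is not $\Gamma$-steeper than $\psi^{\lambda Y}$. In case (i), we have $\phi\ge\phi'$, so they also show that $\phi$ is not $\Gamma$-steeper than $\psi^{\lambda Y}$, a contradiction. In case (ii), we apply case (i) to $\psi^Y$, which is allowed by \eqref{eq:dominated} and Lemma~\ref{lem:monotone}. This gives $Y=cZ$ with $c>0$. Then $\psi^{\lambda Y}=\psi^{\lambda cZ}$, and we contradict the assumption on $\phi'$.

We have shown that, for each $t\in(0,1)$, either $\mathcal D\le t$ or $\mathcal D>t$ holds $\Sigma$-almost everywhere, a.s.\ from every starting point. Hence $\mathcal D$ equals a deterministic constant $t_*$, that is, $Z=t_*(Z+Z')$. Since $\phi\not\equiv0$, we have $t_*>0$, and the result follows.
\end{proof}

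\section{Proof of the main results}\label{sec:main}

We first prove the theorems with an exponent $\vartheta$ given by the construction, and then show that $\vartheta=\theta$. We use the following remark. Let $\psi\colon\R\to[0,1]$, $\beta>0$ and $A'\ge1$. Then
\begin{equation}\label{eq:terminal}
\psi(x+s)\le A'\e^{\beta s}\psi(x)\ \ \forall x\in\R,\,s\ge0
\quad\Longrightarrow\quad g_\beta(\cdot-a)\text{ is $2A'$-steeper than }\psi .
\end{equation}
Indeed, if $g_\beta(x-a)>2A'\psi(x)$ and $y>x$, then $\psi(y)\le\min(1,\e^{\beta(y-a)})\le2g_\beta(y-a)$.

For $\beta>0$, let $\phi^{\beta,n}$ be the solution up to time $n$ with terminal condition $g_\beta(\cdot-\beta^{-1}\log c_n(\beta))$. Thus
\[
\phi_k^{\beta,n}(x)=1-\E_{k,x}\bigl[\exp(-W_n(\beta)/c_n(\beta))\bigr],\qquad\phi_0^{\beta,n}(0)=\tfrac12,
\]
and the terminal condition belongs to $\cH_{\max(\beta,1)}$.

\subsection{Construction of the measure}

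Let $B=2A+1$, and let $\phi$ be a subsequential limit of $(\phi^{B,n})_n$. It is a nondecreasing entire solution with $\phi_0(0)=1/2$. By Proposition~\ref{prop:harnack}, \eqref{eq:terminal} and Proposition~\ref{prop:steep}, there is $\Gamma$ such that $\phi$ is $\Gamma$-steeper than every nondecreasing entire solution. By Lemmas~\ref{lem:additive} and~\ref{lem:tight}, $\phi_k(-\infty)=0$ and $\phi_k(+\infty)=1$ for all $k$. By Proposition~\ref{prop:regular}, $\phi$ is regular, and the measure $Z=Z^\phi$ is finite and atomless.

The translates of $\phi$ have the same properties of regularity and steepness. Proposition~\ref{prop:rigid}(ii) therefore gives $Z^{(s)}=\chi(s)Z$ for a deterministic function $\chi$. This function is nondecreasing and satisfies $\chi(0)=1$ and $\chi(s+s')=\chi(s)\chi(s')$. Hence $\chi(s)=\e^{\vartheta s}$ for some $\vartheta\ge0$, and
\begin{equation}\label{eq:scaling}
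\phi_k(x+s)=1-\E_{k,x}\bigl[\exp(-\e^{\vartheta s}Z)\bigr]=\psi_k^{\e^{\vartheta s}Z}(x).
\end{equation}
Since $\phi_0$ is not constant, $\vartheta>0$. Since $\phi_n\in\cH_A$ for all $n$, \eqref{eq:sum} gives $\vartheta\le A<B$. Letting $s\to\infty$ in \eqref{eq:scaling}, we see that $Z>0$ a.s.\ from every starting point, so the measure $Z$ has full support. Note also that $\E[\e^{-cZ_\infty}]=1/2$ holds only for $c=1$.

\subsection{The partition functions}

Let $\beta\ge\vartheta$, and let $\phi'$ be a subsequential limit of $(\phi^{\beta,n})_n$. By \eqref{eq:scaling}, the solutions $\psi^{\lambda Z}$, $\lambda>0$, are the translates of $\phi$, and they satisfy $\psi^{\lambda Z}_n(x+s)\le\e^{\vartheta s}\psi_n^{\lambda Z}(x)$ for $s\ge0$. By \eqref{eq:terminal} and Proposition~\ref{prop:steep}, there is $\Gamma'$ such that $\phi'$ is $\Gamma'$-steeper than all of them. By Lemma~\ref{lem:tight} and Proposition~\ref{prop:regular}, $\phi'$ is regular. Proposition~\ref{prop:rigid}(ii) gives $Z^{\phi'}=cZ$, and $c=1$ because $\phi_0'(0)=1/2$. So the whole sequence $\phi^{\beta,n}$ converges to $\phi$. Translating the starting point by $\beta^{-1}\log\lambda$, we get
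\begin{equation}\label{eq:laplace}
\E_{k,x}\bigl[\exp(-\lambda W_n(\beta)/c_n(\beta))\bigr]\xrightarrow[n\to\infty]{}\E_{k,x}\bigl[\exp(-\lambda^{\vartheta/\beta}Z)\bigr]
\end{equation}
for all $k$, $x$ and $\lambda>0$. Taking the product over $\cN(k)$ proves Theorem~\ref{thm:main}(ii), with $\vartheta$ in place of $\theta$.

For $\beta=\vartheta$, we conclude with an argument from \cite{BM}. Write $U_n=W_n(\vartheta)/c_n(\vartheta)$. By \eqref{eq:laplace} and the branching property,
\[
\E_{k,x}[H\e^{-\lambda U_n}]\longrightarrow\E_{k,x}[H\e^{-\lambda Z}]
\]
for every bounded $\sF_j$-measurable $H$ and every $j\ge k$. By approximation in $L^1$, this extends to $H=\e^{-Z}$. Expanding the square, we find that $\E_{k,x}[(\e^{-U_n}-\e^{-Z})^2]\to0$. So $U_n\to Z$ in probability from every starting point, which proves Theorem~\ref{thm:main}(i).

\subsection{The maximum and the extremal process}

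Set $a_n=B^{-1}\log c_n(B)$ and $\eta_k^n(x)=\P_{k,x}(M_n>a_n)$. Since $\1_{x>0}\le2g_B(x)$, we have $\eta^n\le2\phi^{B,n}$. Consider a subsequence along which $\eta^n$ converges to an entire solution $\eta$. Then $\eta\le2\phi$, so $\eta$ is regular, and $Z^\eta\le2Z$ by \eqref{eq:sum}. Proposition~\ref{prop:rigid}(i) gives $\eta=\psi^{cZ}$. Moreover, $c>0$, because Proposition~\ref{prop:local} shows that $\eta_0(0)>0$.

By \eqref{eq:scaling}, this means that $\eta=\phi(\cdot+\vartheta^{-1}\log c)$. The functions $\phi_k$ are continuous and strictly increasing, so the convergence of the monotone functions $\eta_k^n$ is locally uniform. From $\eta_0^n(a_n-m_n)=1/2$, we deduce that $m_n-a_n\to\vartheta^{-1}\log c$ along the subsequence, and then that
\begin{equation}\label{eq:max}
\P_{k,x}(M_n>m_n)=\eta^n_k(x+a_n-m_n)\longrightarrow\phi_k(x).
\end{equation}
Every subsequence has a further subsequence of this kind. Hence $(m_n-a_n)$ is bounded, and \eqref{eq:max} holds along the whole sequence. Finally,
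\[
\P(M_n-m_n\le y\mid\sF_k)\longrightarrow\prod_{u\in\cN(k)}\bigl(1-\phi_k(X_u-y)\bigr)=\E\bigl[\exp(-\e^{-\vartheta y}Z_\infty)\bigm|\sF_k\bigr],
\]
which is Theorem~\ref{thm:main}(iii).

We turn to Theorem~\ref{thm:extremal}. The number of particles above $m_n+y$ is at most $\e^{-B(m_n-a_n+y)}W_n(B)/c_n(B)$, and this is tight by \eqref{eq:laplace}. Let $\psi^n$ be the solution up to time $n$ with terminal condition $1-\exp(-f(\cdot-m_n))$. This terminal condition is at most $\1_{x>m_n-r}$ for some $r\in\R$. By \eqref{eq:max}, every subsequential limit of $(\psi^n)$ is at most $\phi(\cdot+r)$. By Proposition~\ref{prop:rigid}(i), it equals $\psi^{cZ}$ for some $c\in[0,\e^{\vartheta r}]$.

For large $n$, define $C_n(f)$ by $\psi_0^{C_n(f)Z}(0)=\psi_0^n(0)$. Along a subsequence where $\psi^n\to\psi^{cZ}$, we have $C_n(f)\to c$. Therefore $(C_n(f))$ is bounded, and $\psi^n_k(x)-\psi_k^{C_n(f)Z}(x)\to0$ for all $(k,x)$. Theorem~\ref{thm:extremal} follows by evaluating at the points $X_u+s$, $u\in\cN(k)$, and using \eqref{eq:scaling}.

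\subsection{Identification of the critical temperature}

Suppose that $\vartheta<\theta$, and pick $\beta\in(\vartheta,\theta)$. By \eqref{eq:laplace}, $W_n(\beta)/c_n(\beta)$ converges in law to a finite variable with Laplace transform $\E[\exp(-\lambda^{\vartheta/\beta}Z_\infty)]$. This variable has infinite mean. On the other hand, by Lemma~\ref{lem:additive}, $W_n(\beta)/\E[W_n(\beta)]$ converges a.s.\ to a variable of mean one. The ratio $\E[W_n(\beta)]/c_n(\beta)$ must then be bounded, so the first limit is in law a finite multiple of the second. This is a contradiction. Hence $\theta\le\vartheta$, and in particular $\theta$ is finite.

For the other inequality, consider
\[
S_n=\frac{W_{n+1}(\vartheta)}{\e^{\kappa_n(\vartheta)}W_n(\vartheta)},\qquad s_n=\frac{c_{n+1}(\vartheta)}{\e^{\kappa_n(\vartheta)}c_n(\vartheta)} .
\]
Given $\sF_n$, the variable $S_n$ is a convex combination of variables of mean one, whose second moments are bounded by \ref{H2}. So $(S_n)$ is uniformly integrable and $\E[S_n]=1$. Since $U_n\to Z_\infty>0$, we have $S_n/s_n\to1$ in probability. It follows that $s_n\to1$, and so
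\[
\log c_n(\vartheta)=\sum_{k<n}\kappa_k(\vartheta)+o(n).
\]
Suppose now that $\theta<\vartheta$, and pick $\beta\in(\theta,\vartheta)$, so that $I(\beta)>0$. As $W_n(\vartheta)^{\beta/\vartheta}\le W_n(\beta)$, Markov's inequality and the convergence of $U_n$ give $\log c_n(\vartheta)\le\frac\vartheta\beta\sum_{k<n}\kappa_k(\beta)+O(1)$. Thus
\[
\limsup_{n\to\infty}\frac1n\sum_{k<n}\Bigl(\frac{\kappa_k(\vartheta)}\vartheta-\frac{\kappa_k(\beta)}\beta\Bigr)\le0 .
\]
But $b\mapsto b\kappa_k'(b)-\kappa_k(b)$ is increasing on $(0,\infty)$, so
\[
\frac{\kappa_k(\vartheta)}\vartheta-\frac{\kappa_k(\beta)}\beta=\int_\beta^\vartheta\frac{b\kappa_k'(b)-\kappa_k(b)}{b^2}\diff b\ge\Bigl(\frac1\beta-\frac1\vartheta\Bigr)\bigl(\beta\kappa_k'(\beta)-\kappa_k(\beta)\bigr).
\]
This contradicts $I(\beta)>0$. Hence $\vartheta=\theta$, which completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:extremal}.\qed

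\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:gibbs}]
The first claim follows from Theorem~\ref{thm:main}(i) and $Z_\infty>0$. Let $\beta>\theta$ and $\alpha=\theta/\beta$. By \eqref{eq:laplace} and the branching property, the conditional Laplace transform of $(W_n(\beta,u)/c_n(\beta))_{u\in\cN(k)}$ given $\sF_k$ converges to
\[
(\lambda_u)_{u\in\cN(k)}\longmapsto\E\Bigl[\exp\Bigl(-\sum_{u\in\cN(k)}\lambda_u^\alpha Z(u)\Bigr)\Bigm|\sF_k\Bigr].
\]
This is the Laplace transform of the masses given to the particles of $\cN(k)$ by $\sum_iq_i\delta_{\zeta_i}$, where, conditionally on the branching random walk, $(q_i,\zeta_i)$ is a Poisson process with intensity a constant times $q^{-1-\alpha}\diff q\,Z(\diff\zeta)$. The total mass is positive and finite. The normalized and ranked weights have the Poisson--Dirichlet law with parameters $(\alpha,0)$ \cite{PY}, and the $\zeta_i$ are independent of them and i.i.d.\ with law $\mu$.
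\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Every realization of the environment satisfies \ref{H1}--\ref{H3}. By the ergodic theorem, a.s.\ $I(b)=\mathbf E[b\kappa_0'(b)-\kappa_0(b)]$ for all rational $b>0$, and hence for all $b>0$ by continuity. Since $I$ is strictly increasing and $\theta\in(0,\infty)$, the number $\theta$ is its unique positive zero.
\end{proof}

\end{document}
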